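\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tD}{\tilde D}
\newcommand{\tx}{\tilde x}

\begin{document}

\title{Computational Complexity of Private Coreset in Symmetric Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask in which normed spaces a differentially private (DP) coreset for $k$-means or
$k$-median, with multiplicative error $1\pm\alpha$, can be computed efficiently. Ghazi et
al.\ (2026) proved that this is hard in $\ell_\infty$ and left other metrics open.

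We show that, for every symmetric norm on $\R^d$, the answer is governed by one number:
the dimension $m$ of the largest copy of $\ell_\infty$ spanned by disjointly supported
vectors. For constant $\alpha$, we give an $\eps$-DP algorithm that runs in time
$n\,(kd\log n)^{\mathrm{poly}(m)}$ on $n$ points and has additive error
$(kd\log n)^{\mathrm{poly}(m)}/(\eps n)$. This is a polynomial-time approximation scheme in
every $\ell_p$ with $p<\infty$, including the Euclidean and Manhattan metrics. Conversely,
if subexponentially secure one-way functions exist, time $2^{m^{\Omega(1)}}/d$ is necessary
even for $k=2$. The classification does not extend to all norms: the nuclear norm contains
no large copy of $\ell_\infty$, yet it is hard even for $k=1$.
\end{abstract}

\section{Introduction}

A coreset for clustering is a weighted set of points that can stand in for the data. Every
choice of $k$ centers has the same cost on both, up to a factor $1\pm\alpha$ and an additive
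error $\beta$. If the coreset is computed under differential privacy (DP)~\cite{DMNS06}, it
can be published once and then clustered as often as one likes at no further privacy cost.

Feldman et al.~\cite{FFKN09} proved that private coresets exist for every $\alpha>0$, with
$\beta$ roughly $\mathrm{poly}(k,d)/(\eps n)$ for $n$ points in dimension $d$. Their
construction takes time exponential in $d$, as do later ones with arbitrarily small
$\alpha$~\cite{GKM20,CGKM21,DHS24}. In polynomial time, only weaker summaries were
available, such as constant-factor semi-coresets~\cite{CDG26}.

Ghazi et al.~\cite{GGK26} gave the first evidence that this barrier is real. Assuming
one-way functions, they ruled out polynomial-time algorithms for $3$-means in $\ell_\infty$
with constant $\alpha$, and in $\ell_2$ with $\alpha=\Theta(1/d^2)$. They asked whether the
Euclidean case is hard for constant $\alpha$, and what happens for two centers, for
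$k$-median, and in other metrics. These are cases of a single question:
\begin{quote}\centering\slshape
Which geometries admit efficient private coresets of arbitrarily good accuracy?
\end{quote}

\subsection{Our Contributions}

We answer this question for all \emph{symmetric} norms, that is, norms invariant under
permutations and sign changes of the coordinates. The \emph{$\ell_\infty$-index} $m$ of such
a norm is the largest number of disjointly supported unit vectors whose sum has norm at most
$2$. Our results hold for the objective that averages the $z$th power of the distance to the
nearest center, for any fixed $z\ge1$. Thus $z=1$ is $k$-median and $z=2$ is $k$-means.

\begin{itemize}
\item \textbf{An algorithm for every symmetric norm.} We compute an $\eps$-DP coreset in
time $n(kd\log n)^E$ with $\beta=(kd\log n)^E/(\eps n)$, where $E=m^{O(\log(2/\alpha))}$
(Theorem~\ref{thm:alg}). The algorithm only needs to evaluate the norm. For $\ell_p$ we have
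$m\le2^p$, so the algorithm is polynomial in $n$, $k$ and $d$ for all fixed $p<\infty$ and
$\alpha>0$. In particular, the constant-factor Euclidean hardness asked about
in~\cite{GGK26} is false.

\item \textbf{Hardness whenever the index is large.} For some constants $\alpha,\beta>0$ and
$k=2$, one-way functions rule out polynomial time when $m\ge d^{\Omega(1)}$.
Subexponentially secure ones force time $2^{m^{\Omega(1)}}/d$ in general
(Theorem~\ref{thm:hard}). For $\ell_\infty$, this settles the cases of two centers and of
$k$-median.

\item \textbf{Hardness in the nuclear norm.} The nuclear norm has cotype $2$~\cite{TJ74}, so
it contains no large copy of $\ell_\infty$. Nevertheless, one-way functions make private
coresets hard in it, for constant $\alpha,\beta$ and a single center
(Theorem~\ref{thm:nuclear}). So $\ell_1$ is easy while its matrix analogue is hard.
\end{itemize}

For constant $k$ and small constant $\alpha,\beta$, the first two results place the
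complexity between $2^{m^{\Omega(1)}}/d$ and $d^{\,m^{O(1)}}$. Under the stronger assumption,
quasi-polynomial time is therefore possible exactly when $m$ is polylogarithmic in $d$. For
$\ell_p$ with growing $p$, this means $p=O(\log\log d)$. Our exponents are large, and we have
not tried to optimize them.

\subsection{Technical Overview}

Up to a small error, the sorted magnitudes of a point take one of polynomially many shapes,
which we call \emph{profiles}. A point is then a profile together with a placement of its
blocks of equal magnitude on the coordinates. Its distance to a center depends only on how
these blocks overlap the level sets of the center. The bound on $m$ lets us discard blocks
that are much smaller than the relevant level sets. It also lets us weight the other blocks
so that the overlaps become linear functionals of bounded norm in a Euclidean space.

We hash the points in that space with $O(\log(kd))$ random hyperplanes. This creates
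polynomially many cells, and inside a typical cell the overlaps with any $k$ centers are
nearly constant. The mean of each cell can be released by the Laplace mechanism.

The main difficulty is to turn this mean back into a point. The mean itself will not do,
since averaging changes the profile and hence the distances. For large blocks we sample the
coordinates independently, and concentration gives a union bound over the centers. Small
blocks have too few coordinates for this to work. We show that their popular positions are
nearly determined by the cell, and we place the remaining ones \emph{uniformly at random}.
The justification is a symmetry argument. The unpopular part of a real point has little
overlap with any $k$ test sets chosen independently of it, including randomly permuted ones.
Equivalently, a randomly permuted copy of that part has little overlap with the original test
sets. This copy is exactly what we sample.

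The resulting error is proportional to the cost of a public set of reference centers. We make
it multiplicative by using each coreset to choose better reference centers for the next.

\subsection{Related Work}

Profiles are a version of the rounded level vectors used for streaming and near neighbor
search in symmetric norms~\cite{BBC17,ANN17}. Grouping points by distance to reference
centers is due to Chen~\cite{Che09}. In Euclidean space, partitions whose parts behave like
single points were built without privacy in~\cite{FSS20,CSS23}; see also~\cite{SW18}. Those
summaries use an offset or an extra coordinate. Boedihardjo, Strohmer and
Vershynin~\cite{BSV21} use noisy cell means to generate private data that preserves marginals
on average.

Our hashing lemma uses hyperplane hashing~\cite{Cha02} and is in the spirit of stochastic
localization~\cite{Eld20}. Our block weights are a finite, elementary form of Pisier's
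factorization theorem~\cite{Pis86}. The lower bounds follow~\cite{GGK26} in reducing from the
signature and PCP argument of~\cite{DNR09,UV20}, with new tests. Theorem~\ref{thm:hard} also
uses James's blocking argument~\cite{Jam64}.

\section{Preliminaries}

Throughout, $d\ge2$, $n\ge4$, and logarithms are base $2$. The exponent $z\ge1$ is fixed, and
constants in $O(\cdot)$ may depend on it. We set $\sgn(0)=1$.

\subsection{Differential Privacy}

A randomized algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-DP} if
$\Pr[\mathcal A(D)\in O]\le e^\eps\Pr[\mathcal A(D')\in O]+\delta$ for every event $O$ and
all datasets $D,D'$ of size $n$ that differ in one point. It is \emph{$\eps$-DP} if
$\delta=0$. Adding Laplace noise of scale $\Delta/\eps$ to each coordinate of a statistic of
$\ell_1$-sensitivity $\Delta$ is $\eps$-DP, and privacy parameters add under adaptive
composition~\cite{DMNS06}.

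\subsection{Coreset Estimation}

Let $\B$ be the unit ball of a norm $\|\cdot\|$, and let
$\dist(x,C)=\min_{c\in C}\|x-c\|$. For a finitely supported distribution $D$, put
$\cost_C(D)=\E_{x\sim D}[\dist(x,C)^z]$. We identify a dataset with its uniform distribution.

\begin{definition}
A finitely supported distribution $\tD$ is a \emph{$(k,\alpha,\beta)$-coreset} of
$D\in\B^n$ if
\[
|\cost_C(\tD)-\cost_C(D)|\le\alpha\,\cost_C(D)+\beta
\qquad\text{for all } C\subset\B \text{ with } 1\le|C|\le k .
\]
A \emph{$(k,\alpha,\beta)$-coreset estimator} outputs one with probability at least $2/3$ on
every $D\in\B^n$.
\end{definition}

The support of $\tD$ need not lie in $\B$. We return to this after Theorem~\ref{thm:rel}. Our
algorithm is stated in the usual real-arithmetic model, with an oracle for the norm and
access to Gaussian and Laplace samples. Our lower bounds are for randomized Boolean circuits,
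and our cryptographic assumptions are against circuits.

\subsection{Symmetric Norms}

We rescale so that $\|e_1\|=1$, which gives $\|x\|_\infty\le\|x\|\le\|x\|_1$. A symmetric
norm is monotone in the magnitudes of the coordinates. More generally, $\|x\|\le\|y\|$ if $y$
\emph{weakly majorizes} $x$, meaning that for every $q$ the $q$ largest magnitudes of $x$ sum
to at most those of $y$~\cite{MOA11}. We extend the norm to all finitely supported sequences
by applying it to their $d$ largest entries. The extension is again a symmetric norm. We call
the coordinates beyond $d$ \emph{fresh}.

\begin{definition}
The \emph{$\ell_\infty$-index} of a symmetric norm on $\R^d$ is the largest $m$ for which
there are disjointly supported $y_1,\dots,y_m\in\R^d$ with all $\|y_i\|\ge1$ and
$\|\sum_iy_i\|\le2$.
\end{definition}

The index is at least $2$. For $\ell_p$ it is $\min\{d,\lfloor2^p\rfloor\}$. For an Orlicz
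norm whose function satisfies $G(2t)\le KG(t)$, such as the Huber norm, it is at most $K$.
For the sum of the $q$ largest magnitudes it is $\Theta(d/q)$.

\subsection{Sanitizing Systems of Equations}

A \emph{system of size $N$} is a list of at most $N$ equations $v_iv_j=\sigma$ over
$v\in\{\pm1\}^N$, where $i\ne j$ and $\sigma\in\{\pm1\}$. An assignment is \emph{good} if it
violates at most a $6/13$ fraction of the equations. A \emph{$g$-sanitizer for size $N$} is a
randomized circuit that receives a public system of size $N$ and $n$ private assignments, for
some $n$. If all $n$ assignments are good, then with probability at least $2/3$ it must
output an efficiently samplable distribution on assignments whose expected violated fraction
is at most $6/13+g$.

The following is the argument of~\cite{DNR09,UV20} in the form we need. We prove it in
Appendix~\ref{app}.

\begin{lemma}\label{lem:uv}
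There are constants $g,c_0>0$ such that the following hold for every constant $\eps>0$.
\begin{itemize}
\item[(a)] If one-way functions exist, there are no $(\eps,c_0/n)$-DP $g$-sanitizers of
circuit size $N^{O(1)}$ for infinitely many $N$.
\item[(b)] If subexponentially secure one-way functions exist, such sanitizers need circuit
size $2^{N^{\Omega(1)}}$.
\end{itemize}
\end{lemma}

\section{Algorithm for Symmetric Norms}

In this section we prove our main result.

\begin{theorem}\label{thm:alg}
Let $\|\cdot\|$ be a symmetric norm on $\R^d$ of index at most $m$, and let
$\alpha,\eps\in(0,1]$. For every $k$ there is an $\eps$-DP $(k,\alpha,\beta)$-coreset
estimator with running time $n(kd\log n)^E$ and
\[
\beta=\frac{(kd\log n)^E}{\eps n},\qquad\text{where } E=m^{O(\log(2/\alpha))}.
\]
\end{theorem}

We first prove a version in which the error is measured against public reference centers.

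\begin{theorem}\label{thm:rel}
Let the norm be as above, let $\theta,\eps\in(0,1]$, and let $S\subset\B$ be a public set
with $1\le|S|\le k$. There is an $\eps$-DP algorithm with running time $n(kd\log n)^E$, where
$E=m^{O(\log(2/\theta))}$, whose output satisfies the following with probability at least
$1-1/(6\log n)$. For all $C\subset\B$ with $1\le|C|\le k$,
\[
|\cost_C(\tD)-\cost_C(D)|\le\theta\big(\cost_C(D)+\cost_S(D)\big)+\frac{(kd\log n)^E}{\eps n}.
\]
The output is supported in $3\B$, and in $\B$ if $S=\{0\}$.
\end{theorem}

The definition in~\cite{GGK26} takes constant $\alpha,\beta$, allows $n$ to be any large
enough polynomial in $d$, and requires coreset points to lie in $\B$. Since
$\cost_{\{0\}}(D)\le1$, Theorem~\ref{thm:rel} with $S=\{0\}$ meets that definition in every
$\ell_p$ with $p<\infty$. (Weights can be replaced by multiplicities, as noted there.)

For the rest of the section, let $\eta\le1/10$ be a sufficiently small constant multiple of
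$\theta$, and put
\[
M=(m+1)^{\lceil2\log(1/\eta)\rceil}\ \ge\ \eta^{-3}.
\]

\subsection{Profiles and Weights}

The next claim is the only place where the index is used.

\begin{claim}\label{cl:growth}
If $y_1,\dots,y_M\in\R^d$ are disjointly supported, then
$\min_i\|y_i\|\le\eta^2\|\sum_iy_i\|$. In particular, if $x,y\in\R^d$ satisfy
$M\cdot\#\{j:|y_j|\ge t\}\le\#\{j:|x_j|\ge t\}$ for all $t>0$, then $\|y\|\le\eta^2\|x\|$.
\end{claim}

\begin{proof}
The sum of any $m+1$ disjointly supported vectors has at least twice the smallest of their
norms. Group the vectors $m+1$ at a time, and repeat $\lceil2\log(1/\eta)\rceil$ times. For
the second statement, the hypothesis says that $M$ disjoint rearranged copies of $|y|$ fit
under $|x|$.
\end{proof}

Define block sizes $b_i$ and boundaries $B_i$ by
\[
B_0=0,\qquad b_i=\lfloor B_{i-1}/M\rfloor+1,\qquad B_i=B_{i-1}+b_i .
\]
The $b_i$ are nondecreasing, and $B_i<(M+1)b_i$. Let $L_0=O(M\log d)$ be the last index with
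$B_{L_0}\le d$.

A \emph{profile} is a sequence $a_1\ge\dots\ge a_L\ge\eta/d$ of integer powers of $1+\eta$,
with $0\le L\le L_0$, such that the vector with $b_i$ entries equal to $a_i$ for each $i$
lies in $\B$. It is a monotone sequence of length $O(M\log d)$ taking $O(M\log d)$ possible
values, so there are $d^{O(M)}$ profiles.

Fix a profile. An \emph{entry} is a triple $e=(j,i,\sigma)$ consisting of a coordinate $j$, a
block $i\in[L]$ and a sign $\sigma$. An \emph{arrangement} is a set $A$ of entries with
distinct coordinates, possibly fresh, whose part $A_i$ in block $i$ has at most $b_i$
elements. It represents the vector $\vec A$ that has value $\sigma a_i$ at coordinate $j$ for
each $(j,i,\sigma)\in A$. Thus $\|\vec A\|\le1$. We call $A$ \emph{full} if $|A_i|=b_i$ for
all $i$ and all its coordinates lie in $[d]$.

\begin{claim}\label{cl:round}
Given $u\in\B$, one can compute a profile and a full arrangement $X$ with
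$\|u-\vec X\|\le3\eta$.
\end{claim}

\begin{proof}
Sort the coordinates by decreasing magnitude. For each $i\le L_0$, replace the magnitudes of
ranks $B_{i-1}+1,\dots,B_i$ by the smallest of them. Set the later ranks to zero, and call the
result $u'$.

For $t>0$, let $n_t=\#\{j:|u_j|>t\}$ and $E_t=\{j:|u'_j|\le t<|u_j|\}$. If $B_i$ is the
largest boundary not exceeding $n_t$, then $|E_t|=n_t-B_i\le b_{i+1}-1\le n_t/M$. The vector
$|u-u'|=\int\mathbf 1_{E_t}\,dt$ is weakly majorized by
$y=\int\mathbf 1_{\{1,\dots,|E_t|\}}\,dt$. The sorted form of $M$ disjoint copies of $y$ is
\[
\int\mathbf 1_{\{1,\dots,M|E_t|\}}\,dt\ \le\ \int\mathbf 1_{\{1,\dots,n_t\}}\,dt,
\]
and the right side is the sorted form of $|u|$. Claim~\ref{cl:growth} gives
$\|u-u'\|\le\eta^2$.

Finally, round the magnitudes of $u'$ down to powers of $1+\eta$, and erase those below
$\eta/d$. Each of these steps costs at most $\eta$.
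\end{proof}

Next we weight the blocks so that small weight implies small norm. Given block weights
$\omega_i$, an entry $e$ of block $i$ has weight $w(e)=\omega_i/b_i$, and
$w(A)=\sum_{e\in A}w(e)$.

\begin{claim}\label{cl:weights}
For every profile with $L\ge1$ one can find, in time $d^{O(M)}$, positive weights $\omega_i$
summing to $1$ such that every arrangement with $w(A)\le M^{-4}$ has $\|\vec A\|\le2\eta$.
\end{claim}

\begin{proof}
For $I\subseteq[L]$, let $a_I$ be the profile vector restricted to the blocks in $I$. We find
weights with
\begin{equation}\label{eq:omega}
\omega(I)\le M^{-3}\quad\Longrightarrow\quad\|a_I\|\le\eta .
\end{equation}
This suffices. Indeed, the blocks with $|A_i|>b_i/M$ have total weight at most
$M\,w(A)\le M^{-3}$, so they contribute norm at most $\eta$. The other blocks contribute at
most $\eta^2$ by Claim~\ref{cl:growth}.

For each $I$, take a functional $f$ of dual norm $1$ with $f(a_I)=\|a_I\|$. Let $\phi_I(i)$ be
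the sum of $|f_j|a_i$ over the coordinates $j$ of block $i$. Then $\phi_I$ is a measure on
$[L]$ with $\phi_I(I)\ge\|a_I\|$ and $\phi_I(I')\le\|a_{I'}\|$ for all $I'$.

Choose sets $I_1,I_2,\dots$ for as long as possible, subject to $\|a_{I_t}\|>\eta$ and
$\phi_{I_s}(I_t)\le\eta/(2M)$ for all $s<t$. Suppose we obtained $M$ sets. Then the sets
$I'_s=I_s\setminus\bigcup_{s<t\le M}I_t$ would be disjoint and would satisfy
$\|a_{I'_s}\|\ge\phi_{I_s}(I'_s)>\eta/2$. This contradicts Claim~\ref{cl:growth}, so the
process stops earlier.

The measure $\phi=\frac1M\sum_s\phi_{I_s}$ has mass at most $1$. By maximality,
$\phi(I)\le\eta/(2M^2)$ implies $\|a_I\|\le\eta$. Take $\omega_i$ proportional to the integer
$\lfloor L\phi(i)\rfloor+1$. These integers sum to at most $2L$, so $\omega\ge\phi/2$. Now
\eqref{eq:omega} follows from $M\ge4/\eta$.

To find such weights, try the at most $4^L$ positive integer vectors of sum at most $2L$, and
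check \eqref{eq:omega} on all $2^L$ sets.
\end{proof}

\subsection{Comparing Distances}

For $c\in\R^d$, let $\hat c$ be $c$ with its nonzero magnitudes rounded down to powers of
$1+\eta$. Say that coordinate $j$ is \emph{comparable} to block $i$ if
$\eta a_i\le|\hat c_j|\le a_i/\eta$. Block $i$ is \emph{crowded} if more than $2M^2b_i$
coordinates are comparable to it.

A \emph{bin} of $c$ is a nonempty set $\{(j,i,\sigma):\hat c_j=u\}$, where $i$ is an uncrowded
block, $\sigma$ is a sign, and $\eta a_i\le|u|\le a_i/\eta$. Each block has at most
$4(1+2\log_{1+\eta}(1/\eta))\le M$ bins. The union $U_c$ of all bins has at most $4M^2b_i$
entries in block $i$. For arrangements $A$ and $A'$, define
\[
\Delta_c(A,A')=\sum_i|w(A_i)-w(A'_i)|+\sum_{\text{bins }Q}|w(A\cap Q)-w(A'\cap Q)| .
\]

\begin{lemma}\label{lem:compare}
If $\Delta_c(A,A')\le M^{-4}/2$, then
$\big|\,\|\vec A-c\|-\|\vec{A'}-c\|\,\big|\le8\eta(1+\|c\|)$.
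\end{lemma}

\begin{proof}
We modify $\vec A-c$ and $\vec{A'}-c$ in four steps, and bound the change in each norm.

First, replace $c$ by $\hat c$. This costs at most $\eta\|c\|$.

Second, delete the set $I$ of crowded blocks. For $t>0$, let $i$ be the last block of $I$ with
$a_i\ge t$, if there is one. Then $a_I$ has at most $B_i<2Mb_i$ entries of magnitude at least
$t$, while $\hat c/\eta$ has more than $2M^2b_i$ such entries. Claim~\ref{cl:growth} gives
$\|a_I\|\le\eta\|c\|$, which bounds the cost.

Third, delete entries until the two arrangements have the same count in every bin. Then delete
entries outside the bins until they have the same count in every block. Each arrangement loses
weight at most $2\Delta_c(A,A')\le M^{-4}$. By Claim~\ref{cl:weights}, this costs at most
$2\eta$.

Fourth, consider a remaining entry $(j,i,\sigma)$ that lies in no bin. Coordinate $j$ holds
the sum of $\sigma a_i$ and $-\hat c_j$, and one of these terms is smaller in magnitude than
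$\eta$ times the other. Move the smaller term to an unused fresh coordinate. The moved terms
form a vector of norm at most $\eta(1+\|c\|)$, so this costs at most $2\eta(1+\|c\|)$.

The resulting vector has a magnitude $|\sigma a_i-u|$ for each entry in a bin, a magnitude
$a_i$ for each other entry, and a magnitude $|\hat c_j|$ for each coordinate $j$ not occupied
by an entry in a bin. This multiset depends only on $\hat c$ and on the bin and block counts.
So the two resulting vectors have equal norms. Each norm has changed by at most
$4\eta(1+\|c\|)$.
\end{proof}

\subsection{Hashing and Sampling}

Identify a set of entries with its indicator function. For functions on the entries with
coordinates in $[d]$, put $\langle f,f'\rangle=\sum_ew(e)f(e)f'(e)$ and
$|f|=\langle f,f\rangle^{1/2}$. Every full arrangement is then a unit vector.

A \emph{hash} is a map $h(X)=(\sgn\langle g_1,X\rangle,\dots,\sgn\langle g_r,X\rangle)$, where
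the $g_l$ are independent standard Gaussians in this Euclidean space. Draw independent hashes
$h_1,\dots,h_{J_0}$ and a uniform $J\in\{0,\dots,J_0-1\}$. The \emph{cell} of $X$ is
$(h_1(X),\dots,h_J(X))$. For a random full arrangement $X$, independent of these choices, let
$\mu$ be the mean of $X$ over its cell. Thus $\mu(e)$ is the conditional probability that
$e\in X$.

\begin{lemma}\label{lem:hash}
Let $\mathcal T$ be a set of at most $K$ vectors of length at most $R$. It may depend on $J$,
on $h_1,\dots,h_J$, on the cell of $X$, and on further independent randomness. Then
\[
\E\max_{t\in\mathcal T}|\langle t,X-\mu\rangle|
\le R\Big(J_0^{-1/2}+2\sqrt{\pi\ln(2K)/r}\Big).
\]
\end{lemma}

\begin{proof}
Let $\mu_j$ be the conditional mean of $X$ given $h_1,\dots,h_j$ and their values at $X$. This
is a martingale in the unit ball, so $\sum_j\E|\mu_{j+1}-\mu_j|^2\le1$. Hence
$\E|\mu_{J+1}-\mu_J|\le J_0^{-1/2}$. Since $\mu=\mu_J$, this accounts for the first term.

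Let $g_1,\dots,g_r$ be the Gaussians of $h_{J+1}$, which are independent of $(X,\mathcal T)$.
Define
\[
\mathrm{est}(t)=\frac{\sqrt{\pi/2}}{r}\sum_{l=1}^r\sgn\langle g_l,X\rangle\,\langle g_l,t\rangle .
\]
Given $X$ and $t$, each summand is distributed as $\langle t,X\rangle|G|+|t^\perp|G'$. Here
$G,G'$ are independent standard normals, and $t^\perp$ is the part of $t$ orthogonal to $X$.
This function of $(G,G')$ is $|t|$-Lipschitz and has mean $\sqrt{2/\pi}\,\langle t,X\rangle$.
So $\mathrm{est}(t)-\langle t,X\rangle$ is centered and subgaussian with variance proxy
$\pi R^2/(2r)$. Therefore
\[
\E\max_t|\mathrm{est}(t)-\langle t,X\rangle|\le R\sqrt{\pi\ln(2K)/r}.
\]
Both $\mathcal T$ and $\mathrm{est}$ are determined by $J$, the first $J+1$ hashes, their
values at $X$, and the further randomness. Conditioning on these and applying Jensen's
inequality gives the same bound with $\mu_{J+1}$ in place of $X$. The triangle inequality
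finishes the proof.
\end{proof}

Set
\[
\gamma=M^{-8},\qquad K_1=(k+1)2^{ML_0},\qquad H=8\gamma^{-2}\ln(2K_1).
\]
Call block $i$ and its entries \emph{heavy} if $b_i<H$, and \emph{light} otherwise. The sizes
of the heavy blocks sum to at most $(M+1)H$. We fix the hash parameters as
\[
K=K_1+2(k+1)+2^{(M+1)H/\gamma},\qquad J_0=4\gamma^{-3},\qquad
r=\lceil16\pi\gamma^{-3}\ln(2K)\rceil .
\]
Then $rJ_0=M^{O(1)}\log(kd)$, so there are $(kd)^{M^{O(1)}}$ cells.

The procedure $\mathsf{Sample}(\mu)$ takes nonnegative numbers $\mu(e)$ that sum to at most
$1$ at each coordinate, and does the following.
\begin{itemize}
\item Independently at each coordinate $j\in[d]$, pick at most one entry. A light entry $e$ is
picked with probability $\mu(e)$, and a heavy one with probability $\mu(e)^2$. Call the
resulting set $Y^0$.
\item Delete excess entries by a fixed rule, leaving an arrangement $Y$ with
$|Y_i|=\min\{|Y^0_i|,b_i\}$.
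\item Let $W$ be a uniformly random arrangement on $[d]$ with $b_i-|Y_i|$ entries in each heavy
block $i$ and none in the light blocks.
\item Output $v/\max\{1,\|v\|\}$, where $v=\vec Y+\vec W$.
\end{itemize}
For the empty profile there is a single cell, and the output is $0$.

\begin{lemma}\label{lem:sample}
Let $X$ be any random full arrangement, and let $X'=\mathsf{Sample}(\mu)$ for the mean $\mu$
of its cell. Fix $C\subset\R^d$ with $|C|\le k$. With probability at least $1-\eta$ over $X$,
the hashing and the sampling,
\[
\big|\,\|X'-c\|-\|\vec X-c\|\,\big|\le48\eta(1+\|c\|)\qquad\text{for all }c\in C .
\]
\end{lemma}

\begin{proof}
Add the origin to $C$. A superscript $\mathrm h$ or $\mathrm l$ denotes the heavy or light
part of a set of entries.

\emph{A coupling.} Let $Z=X^{\mathrm h}\setminus Y$. It has at least $b_i-|Y_i|$ entries in
each heavy block $i$. Choose $Z'\subseteq Z$ with exactly that many. Let $\Pi$ be an
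independent, uniformly random signed permutation of $[d]$, acting on entries. Given everything
but $\Pi$, the arrangement $\Pi(Z')$ has the distribution prescribed for $W$. So we may assume
$W=\Pi(Z')$.

\emph{The tests.} Let $F$ be the set of heavy entries with $\mu(e)\ge\gamma$. It has at most
$b_i/\gamma$ entries in block $i$, because $\mu$ sums to $b_i$ there. Let $\mathcal U$ consist
of the sets $U_c$ and $\Pi^{-1}(U_{c-\vec Y})$ for $c\in C$. Let $\mathcal T$ consist of
\begin{itemize}
\item[(T1)] for each $c\in C$, all $\pm1$ combinations of the indicators of its light bins;
\item[(T2)] all functions that are $\pm1$ on $F$ and zero elsewhere;
\item[(T3)] the indicators of $U^{\mathrm h}\setminus F$ for $U\in\mathcal U$.
\end{itemize}
There are at most $K$ tests. Each takes values in $[-1,1]$ and has at most $b_i/\gamma$
nonzero values in block $i$, so it has length at most $\gamma^{-1/2}$. The tests depend on $X$
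only through its cell. By Lemma~\ref{lem:hash},
\[
\zeta:=\max_{t\in\mathcal T}|\langle t,X-\mu\rangle|\qquad\text{satisfies}\qquad\E\zeta\le\gamma .
\]

\emph{Heavy blocks.} The tests (T2) give $\sum_{e\in F}w(e)|X(e)-\mu(e)|\le\zeta$. Taking
expectations,
\[
\E\sum_{e\in F}2w(e)\mu(e)(1-\mu(e))\le\gamma .
\]
Given the cell, $X$ and $Y^0$ are independent. So a heavy entry lies in $Y^0\setminus X$ with
probability $\mu^2(1-\mu)\le\mu(1-\mu)$. It lies in $X\setminus Y^0$ with probability
$\mu(1-\mu^2)\le2\mu(1-\mu)$. The heavy entries of $Y^0$ outside $F$ have expected weight at
most $\gamma\sum_ew(e)\mu(e)=\gamma$. Therefore
\begin{equation}\label{eq:heavy1}
\E\,w\big((Y^0\setminus X)^{\mathrm h}\big)\le2\gamma,\qquad
\E\,w\big((X\setminus Y^0)\cap F\big)\le\gamma .
\end{equation}
Passing from $Y^0$ to $Y$ deletes at most $|Y^0_i\setminus X|$ entries from block $i$. Hence
$\E\,w(Z\cap F)\le3\gamma$.

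Every $U\in\mathcal U$ has at most $4M^2b_i$ entries in block $i$, and $\mu<\gamma$ on
$U^{\mathrm h}\setminus F$. So the tests (T3) give
$w(Z\cap U)\le w(Z\cap F)+4M^2\gamma+\zeta$, and
\begin{equation}\label{eq:heavy2}
\kappa:=\max_{U\in\mathcal U}w(Z\cap U)\qquad\text{satisfies}\qquad\E\kappa\le(4M^2+4)\gamma .
\end{equation}

\emph{Light blocks.} Condition on the hashing and the cell. For a light block $i$, the size
$|Y^0_i|$ is a sum of independent Bernoulli variables with total mean $b_i\ge H$. Thus
\[
\nu_1:=\sum_{i\text{ light}}|w(Y^0_i)-\omega_i|\qquad\text{satisfies}\qquad
\E\nu_1\le H^{-1/2}\le\gamma .
\]
For a test $t$ in (T1), $\langle t,Y^0-\mu\rangle$ is a sum of independent centered terms, one
per coordinate. Each is at most $2/H$ in magnitude, and their total variance is at most $1/H$.
There are at most $K_1$ such tests. By Bernstein's inequality, the maximum $\nu_2$ of
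$|\langle t,Y^0-\mu\rangle|$ over them satisfies
\[
\E\nu_2\le\sqrt{2\ln(2K_1)/H}+\ln(2K_1)/H\le\gamma .
\]

\emph{Conclusion.} Let $W^\sharp$ be $W$ moved to fresh coordinates, so that it meets no bin.
Then $Y\cup W^\sharp$ is an arrangement with exactly $b_i$ entries in each heavy block. For
every $c\in C$,
\begin{align*}
\Delta_c(X,\,Y\cup W^\sharp)
&\le\underbrace{\nu_1}_{\text{block sizes}}
+\underbrace{\zeta+\nu_2+\nu_1}_{\text{light bins}}
+\underbrace{\kappa+w\big((Y^0\setminus X)^{\mathrm h}\big)}_{\text{heavy bins}},\\
\Delta_{c-\vec Y}(W,\,W^\sharp)
&=w(W\cap U_{c-\vec Y})=w\big(Z'\cap\Pi^{-1}(U_{c-\vec Y})\big)\le\kappa .
\end{align*}
The two upper bounds do not depend on $c$. By \eqref{eq:heavy1} and \eqref{eq:heavy2}, their
sum has expectation at most $(8M^2+14)\gamma\le M^{-5}$. By Markov's inequality, both are at
most $M^{-4}/2$ except with probability $2/M\le\eta$.

In that event, Lemma~\ref{lem:compare} shows that $\|\vec Y+\vec{W^\sharp}-c\|$ is within
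$8\eta(1+\|c\|)$ of $\|\vec X-c\|$. Applied with center $c-\vec Y$, it shows that the same
quantity is within $8\eta(2+\|c\|)$ of $\|v-c\|$. So $\|v-c\|$ and $\|\vec X-c\|$ differ by at
most $24\eta(1+\|c\|)$. The case $c=0$ gives $\|v\|\le1+24\eta$, so the final normalization
moves $v$ by at most $24\eta$.
\end{proof}

\subsection{The Private Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
For a data point $x$, let $s$ be its nearest point in $S$. Let $\rho$ be the smallest of
$2,1,\frac12,\dots,2^{-\lceil\log n\rceil}$ that is at least $\|x-s\|$, so that
$\rho\le2\|x-s\|+1/n$. Apply Claim~\ref{cl:round} to $(x-s)/\rho$. The \emph{type} of $x$
consists of $s$, $\rho$ and the resulting profile. The algorithm repeats the following
$T=O(\eta^{-2}kd\log n)$ times, independently.
\begin{itemize}
\item Draw the hashing for every possible type. A \emph{bucket} is a type together with a
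cell. There are $(kd\log n)^{M^{O(1)}}$ buckets, and we process the empty ones too.
\item For each bucket, coordinate $j$, block $i$ and sign $\sigma$, count the points of the
bucket whose arrangement contains $(j,i,\sigma)$. Also count those with no entry at $j$. Add
Laplace noise of scale $2dT/\eps$ to every count, and replace negative results by zero.
\item For each bucket, normalize the noisy counts at each coordinate to a probability vector,
arbitrarily if they all vanish. This gives $\tilde\mu$. Let $\tilde n$ be the sum of the noisy
counts at coordinate $1$. Output $s+\rho\cdot\mathsf{Sample}(\tilde\mu)$ with weight
$\tilde n/(nT)$.
\end{itemize}
At the end, the weights are rescaled to sum to $1$. (If they all vanish, we output the origin.)

The counts of one repetition have $\ell_1$-sensitivity $2d$, so the algorithm is $\eps$-DP. The
bounds on the running time and the support are immediate. It remains to prove accuracy.

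\emph{Without noise.} Fix $C$, and let
\[
\Gamma=\E_{x\sim D}(\rho+\dist(x,C))^z=O\big(\cost_C(D)+\cost_S(D)+1/n\big).
\]
Let $x$ be a random data point of a given type, and let $x'$ be the output for its bucket in
one repetition. Apply Lemma~\ref{lem:sample} to the centers $(c-s)/\rho$, and include the error
from Claim~\ref{cl:round}. With probability at least $1-\eta$, all $c\in C$ satisfy
\[
\big|\,\|x'-c\|-\|x-c\|\,\big|\le51\eta(\rho+\|c-s\|)\le102\eta(\rho+\|x-c\|).
\]
In that event, $|\dist(x',C)^z-\dist(x,C)^z|=O(\eta)(\rho+\dist(x,C))^z$. In every case we have
$\|x'-x\|\le2\rho$, so the same bound holds with $O(1)$ in place of $O(\eta)$. Moreover,
$\rho+\dist(x,C)$ varies by a factor of at most $3$ within a type.

Hence the cost of one repetition, with its weights summing to $1$, has expectation
$\cost_C(D)\pm O(\eta)\Gamma$. It always lies in $[0,2^z\Gamma]$. By Hoeffding's inequality,
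the average over the repetitions is $\cost_C(D)\pm O(\eta)\Gamma$ except with probability
$2e^{-\Omega(T\eta^2)}$.

Take a union bound over the at most $(3n)^{dk}$ tuples from a $1/n$-net of $\B$. Our choice of
$T$ makes the failure probability at most $1/(12\log n)$. Moving centers to the net changes any
cost by $O(1/n)$. This gives the claimed bound for all $C$, if $\eta/\theta$ is small enough.

\emph{With noise.} Consider a bucket with $\hat n$ points, and let $\Lambda$ be the $\ell_1$
norm of its noise. Then $|\tilde n-\hat n|\le\Lambda$ and
$\hat n\|\tilde\mu-\mu\|_1\le2\Lambda$. The procedure $\mathsf{Sample}$ uses its argument only
to draw $Y^0$. So its outputs on $\mu$ and $\tilde\mu$ can be coupled to differ with
probability at most $2\|\tilde\mu-\mu\|_1$.

All distances involved are at most $4$. So the noise changes all costs simultaneously by at
most a random quantity of expectation $O(\sum\E\Lambda/(nT))$, where the sum is over
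repetitions and buckets. The total weight is within $\sum\Lambda/(nT)$ of $1$, so the final
rescaling obeys the same bound. This expectation is at most $(kd\log n)^{M^{O(1)}}/(\eps n)$.
Markov's inequality, with failure probability $1/(12\log n)$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We use Theorem~\ref{thm:rel} with $k'=k\lceil\ln n\rceil+1$ centers,
$\theta=\alpha/(9\cdot3^z)$, and privacy parameter $\eps/(\lceil\log n\rceil+1)$. Let
$\beta_0\ge1/n$ be its additive error. Start with $S=\{0\}$, and repeat the following
$\lceil\log n\rceil$ times.
\begin{itemize}
\item Compute $\tD$ from $D$ and $S$. Project its points radially onto $\B$ to obtain a set of
candidates.
\item Starting from $\{0\}$, greedily add $k\lceil\ln n\rceil$ candidates, each time reducing
the cost on $\tD$ as much as possible. Let the result $S'$ be the next $S$.
\end{itemize}
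Then apply Theorem~\ref{thm:rel} once more and return its output. The whole algorithm is
$\eps$-DP, and all calls succeed with probability at least $2/3$.

Let $C^*\subset\B$ be an optimal set of $k$ centers for $D$, with cost $\mathrm{OPT}$. For each
$c\in C^*$, take the point $y$ closest to $c$ in its cluster of $\tD$. The projection of $y$ is
within $2\|y-c\|$ of $c$. So some $k$ candidates have cost at most $3^z\cost_{C^*}(\tD)$ on
$\tD$. Each greedy step closes at least a $1/k$ fraction of the gap to this value, and the
initial cost is at most $3^z$. Hence
\[
\cost_{S'}(\tD)\le3^z\big(\cost_{C^*}(\tD)+1/n\big).
\]
Applying the guarantee of Theorem~\ref{thm:rel} to both $S'$ and $C^*$ gives
\[
\cost_{S'}(D)\le4\cdot3^z\,\mathrm{OPT}+\tfrac12\cost_S(D)+O(\beta_0).
\]
Initially $\cost_S(D)\le1$, so the last $S$ has cost at most
$8\cdot3^z\,\mathrm{OPT}+O(\beta_0)$. For any $C\subset\B$ with $|C|\le k$, we have
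$\mathrm{OPT}\le\cost_C(D)$. The final error is therefore at most
\[
\theta(1+8\cdot3^z)\cost_C(D)+O(\beta_0)\le\alpha\,\cost_C(D)+O(\beta_0).\qedhere
\]
\end{proof}

\section{Hardness in Norms of Large Index}

We now show that an exponential dependence on a power of the index is necessary.

\begin{theorem}\label{thm:hard}
Fix $\eps>0$. There are constants $\alpha,\beta>0$ with the following property. For each $d$,
take a symmetric norm on $\R^d$ of index $m(d)$. Suppose it has an $(\eps,c_0/n)$-DP
$(2,\alpha,\beta)$-coreset estimator of circuit size $\mathsf{size}(d)$, for some $n=n(d)$.
\begin{itemize}
\item[(a)] If one-way functions exist and $m(d)\ge d^{\Omega(1)}$, then $\mathsf{size}(d)$ is
superpolynomial.
\item[(b)] If subexponentially secure one-way functions exist, then
$d\cdot\mathsf{size}(d)\ge2^{m(d)^{\Omega(1)}}$ whenever $m(d)$ is large enough.
\end{itemize}
\end{theorem}

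The proof finds a nearly isometric copy of $\ell_\infty$ and tests each equation with two
centers. Further tests force the coreset to be nearly Boolean on this copy.

\begin{proof}
Let $\alpha=\beta=\xi$, for a small constant $\xi$ depending on $g$ and $z$. We turn the
estimator into a $g$-sanitizer for size $N=m^{\Omega(1)}$, of circuit size polynomial in $d$
and $\mathsf{size}(d)$. Both parts then follow from Lemma~\ref{lem:uv}.

\emph{The embedding.} Choose an integer $q$ with $(1+\xi)^q\ge2$, and let
$N=\lfloor m^{1/q}\rfloor\ge3$. Take the $m$ vectors that witness the index. Let $\psi(j)$ be
the least norm of a sum of $N^j$ of them. Since $\psi(0)\ge1$ and $\psi(q)\le2$, some $j<q$ has
$\psi(j+1)\le(1+\xi)\psi(j)$. Split a sum attaining $\psi(j+1)$ into $N$ groups of $N^j$ terms,
and normalize each group. This gives disjointly supported unit vectors $y_1,\dots,y_N$ with
$\|\sum_iy_i\|\le1+\xi$.

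Let $f_i$ be a functional of dual norm $1$, supported on the support of $y_i$, with
$f_i(y_i)=1$. Define $\iota(u)=\frac14\sum_iu_iy_i$ and $P(x)=4(f_1(x),\dots,f_N(x))$. Then
\[
4\|\iota(u)\|\le(1+\xi)\|u\|_\infty,\qquad\|P(x)\|_\infty\le4\|x\|,\qquad P(\iota(u))=u .
\]
These maps are hard-wired into the circuit. Rounding their coefficients to $O(\log d)$ bits
only perturbs the $O(\xi)$ terms below.

The sanitizer replaces each input assignment $v$ by $\iota(v)\in\B$ and runs the estimator. It
outputs the distribution of $\sgn(u)$, where $u=P(\tx)$ and $\tx\sim\tD$. It inherits the
privacy guarantee.

Suppose $\tD$ is a coreset. Let $C$ be a pair of points of $[-2,2]^N$. The coreset guarantee for
the centers $\iota(C)\subset\B$ gives
\begin{equation}\label{eq:transfer}
\E\,\dist_\infty(u,C)^z\le\E\,\dist_\infty(v,C)^z+O(\xi),
\end{equation}
where $v$ is a random input assignment and $\dist_\infty$ is the $\ell_\infty$ distance.

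\emph{The coordinates are nearly Boolean.} Let $G_i=\dist_\infty(u,\{\pm2e_i\})$ and
$t_i=|u_i|$. Every $v\in\{\pm1\}^N$ is at distance $1$ from $\{\pm2e_i\}$. So
\eqref{eq:transfer} and Jensen's inequality give $\E G_i\le1+O(\xi)$. For $j\ne i$ we have
$G_i\ge\max\{2-t_i,t_j\}$, and hence
\[
G_i+G_j\ge2+|2-t_i-t_j| .
\]
Thus $\E|2-t_i-t_j|=O(\xi)$ for all $i\ne j$. For three distinct indices,
\[
2(1-t_i)=(2-t_i-t_j)+(2-t_i-t_l)-(2-t_j-t_l).
\]
It follows that $\E|1-t_i|=O(\xi)$ for every $i$.

\emph{The equations are preserved.} For an equation $v_iv_j=\sigma$, take
$C=\{\pm2(e_i+\sigma e_j)\}$. A Boolean point is at distance $1$ from $C$ if it satisfies the
equation, and at distance $3$ otherwise. Except with probability $O(\sqrt\xi)$, both $u_i$ and
$u_j$ are within $\sqrt\xi$ of their signs. In that event, $\dist_\infty(u,C)\ge1-\sqrt\xi$,
and $\dist_\infty(u,C)\ge3-\sqrt\xi$ if $\sgn(u)$ violates the equation. So
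\eqref{eq:transfer} yields
\[
\Pr[\sgn(u)\text{ violates the equation}]\le\Pr[v\text{ violates the equation}]+O(\sqrt\xi).
\]
Average over the equations. If the inputs are good, the expected violated fraction is at most
$6/13+O(\sqrt\xi)$. This is at most $6/13+g$ for small $\xi$.
\end{proof}

\section{Hardness in the Nuclear Norm}

In this section, $\|x\|$ is the average singular value of a real $q\times q$ matrix $x$, and
$\tau(x)=\mathrm{tr}(x)/q$.

\begin{theorem}\label{thm:nuclear}
Fix $\eps>0$, and assume that one-way functions exist. For some constants $\alpha,\beta>0$, the
nuclear norm has no polynomial-size $(\eps,c_0/n)$-DP $(1,\alpha,\beta)$-coreset estimator.
\end{theorem}

The data will be diagonal sign matrices, which lie in a copy of $\ell_1$. An off-diagonal center
can couple two of their coordinates, which no center inside $\ell_1$ can do.

\begin{proof}
Let $\alpha=\beta=\xi$ be a small constant. We again build a $g$-sanitizer for size $N$ and
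appeal to Lemma~\ref{lem:uv}.

By repeating equations, we may assume that the system has exactly $N^2$ of them. This changes
every violated fraction by $O(1/N)$. Let $q=2N^2$, and index the rows and columns by the
occurrences of variables in the equations. Replace each input assignment by the diagonal matrix
that lists its values on these occurrences, and run the estimator. The output distribution
draws $\tx\sim\tD$. It then sets each variable to the sign of the diagonal entry of $\tx$ at a
uniformly random occurrence of that variable. Suppose that $\tD$ is a coreset and that $N$ is
large.

\emph{The coreset is nearly diagonal.} Let $c$ be a uniformly random diagonal sign matrix. Each
data point $x$ has $\|x\|=1$ and $\E_c\|x-c\|^z=1+o(1)$. Hence
\begin{equation}\label{eq:nuc}
\E\|\tx\|^z\ge1-O(\xi),\qquad\E\|\tx-c\|^z\le1+O(\xi).
\end{equation}
Put $y=I-c\tx$. Then $\|y\|=\|\tx-c\|$ and $\E_c\tau(y)=1$, so $\E[\|y\|-\tau(y)]=O(\xi)$.

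Write $y=U|y|$ with $U$ orthogonal and $|y|$ positive semidefinite. Applying Cauchy--Schwarz to
the product of $(U-I)|y|^{1/2}$ and $|y|^{1/2}$ gives
\[
\big\|\,y-|y|\,\big\|\le\sqrt{2(\|y\|-\tau(y))\,\|y\|}\,.
\]
Since $|y|$ is symmetric, it follows that $\E\|y-y^\top\|=O(\sqrt\xi)$. Now
$\|y-y^\top\|=\|\tx-c\,\tx^\top c\|$, and $\E_c[c\,\tx^\top c]$ is the diagonal part
$\mathrm{diag}(u)$ of $\tx$. By convexity,
\begin{equation}\label{eq:diag}
\E\|\tx-\mathrm{diag}(u)\|=O(\sqrt\xi).
\end{equation}

\emph{The diagonal is nearly Boolean.} Taking the diagonal part does not increase the norm, so
$\E_c\|\tx-c\|\ge\frac1q\sum_j\max\{1,|u_j|\}$. By \eqref{eq:nuc},
\[
\E\,\tfrac1q\sum_j(|u_j|-1)_+=O(\xi).
\]
By convexity we also have $\E_c\|\tx-c\|^z\ge\max\{1,\|\tx\|\}^z$. So \eqref{eq:nuc} gives first
$\E(\|\tx\|^z-1)_+=O(\xi)$ and then $\E(1-\|\tx\|^z)_+=O(\xi)$. Thus $\E\|\tx\|\ge1-O(\xi)$, and
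\eqref{eq:diag} gives $\E\frac1q\sum_j|u_j|\ge1-O(\sqrt\xi)$. Combining these bounds, the matrix
$\bar x=\mathrm{diag}(\sgn(u))$ satisfies $\E\|\tx-\bar x\|=O(\sqrt\xi)$.

\emph{The equations are preserved.} Permute the occurrences of each variable uniformly and
independently. Each equation $v_iv_j=\sigma$ then receives a pair of indices $(o,o')$, and these
pairs partition $[q]$. Let $c'$ be the signed permutation matrix with $c'_{oo'}=1$ and
$c'_{o'o}=\sigma$ for every pair. It lies in $\B$.

For a diagonal sign matrix $x$, the difference $x-c'$ splits into $2\times2$ blocks. A block has
singular values $(2,0)$ if $x_{oo}x_{o'o'}=\sigma$, and $(\sqrt2,\sqrt2)$ otherwise. Hence
\[
\|x-c'\|=1+(\sqrt2-1)\cdot(\text{fraction of violated pairs}).
\]
For a good input, this fraction is at most $6/13+o(1)$, whatever the permutations are. By the
coreset guarantee, Jensen's inequality and the previous step, the expected fraction for $\bar x$
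is at most $6/13+O(\sqrt\xi)$. Each equation involves two distinct variables. So, averaged over
the permutations, this is exactly the expected violated fraction of our output. It is at most
$6/13+g$ for small $\xi$.
\end{proof}

\section{Conclusion and Open Questions}

Among symmetric norms, large copies of $\ell_\infty$ are the only obstacle to efficient private
coresets. The hardness found in~\cite{GGK26} extends to every norm of polynomially large index,
and it disappears in every fixed $\ell_p$ with $p<\infty$.

Several questions remain. We do not determine which norms of unbounded but polylogarithmic index
allow polynomial, rather than quasi-polynomial, time. Our additive error has an exponent that
grows with $1/\alpha$, and we do not know the best exponent achievable in polynomial time.
Finally, Theorem~\ref{thm:nuclear} shows that a classification of general norms needs a
different invariant. The Schatten $p$-norms with $1<p<\infty$ and $p\ne2$ are a natural next
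case.

\appendix

\section{Proof of Lemma~\ref{lem:uv}}\label{app}

\subsection{Background}

\paragraph{Signatures.} One-way functions imply signature schemes that are existentially
unforgeable under chosen-message attacks~\cite{Rom90}. The reduction has polynomial loss, so
subexponentially secure one-way functions give schemes secure against circuits of size
$2^{\lambda^{\Omega(1)}}$. Here $\lambda$ is the security parameter, and we sign $\lambda$-bit
messages.

\paragraph{PCPs.} We use the PCP theorem~\cite{AS98,ALM98} in its witness-preserving form, as
in~\cite{UV20}. There are a constant $g_0>0$ and three polynomial-time maps. The first sends a
circuit $V$ to a 3-CNF formula with three distinct variables per clause. The second sends an
accepted input of $V$ to a satisfying assignment. The third sends any assignment violating at
most a $g_0$ fraction of the clauses to an accepted input of $V$.

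\subsection{The Construction and Hardness Argument}

Following~\cite{GJS76}, replace each clause $a\vee b\vee c$ by ten clauses that use a new
variable $y$:
\[
a,\quad b,\quad c,\quad y,\quad
\bar a\vee\bar b,\quad\bar a\vee\bar c,\quad\bar b\vee\bar c,\quad
a\vee\bar y,\quad b\vee\bar y,\quad c\vee\bar y .
\]
The best choice of $y$ satisfies seven of these if the original clause holds, and six otherwise.

Next, add a variable $v_0$, and read a literal as true when it equals $v_0$. Replace a unit
clause $a$ by two copies of the equation $av_0=1$. Replace a clause $a\vee b$ by the equations
$av_0=1$, $bv_0=1$ and $ab=-1$. In both cases, two equations hold if the clause is true and none
hold if it is false.

Each original clause has now become $26$ equations. The best choice of $y$ violates $12$ of them
if the clause holds, and $14$ otherwise. So accepted inputs of $V$ give good assignments.
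Conversely, any assignment violating at most a $6/13+2g$ fraction decodes to an accepted input,
where $g=g_0/26$.

Suppose we have an $(\eps,c_0/n)$-DP $g$-sanitizer for size $N$, with $c_0=g/12$. Let $V$ verify
message--signature pairs under a random verification key. Choose $\lambda=N^{\Omega(1)}$ so that
the resulting system has size $N$. If $n>2^{\lambda/2}$, the sanitizer is already as large as
claimed, so assume otherwise.

Obtain signatures on $n$ independent uniform messages, and encode them as good assignments. Run
the sanitizer, sample one assignment from its output, and decode it. By Markov's inequality,
this yields a valid signed message with probability at least $\frac23\cdot\frac g2=g/3$.

Suppose that, with probability at least $g/6$, the message is one of the $n$ input messages. Then
for some $i$ it is the $i$th one with probability at least $g/(6n)$. Replace the $i$th assignment
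by the encoding of a fresh signed message. The output is now independent of the $i$th message, so
it equals that message with probability at most $2^{-\lambda}$. Privacy gives
\[
\frac{g}{6n}\le e^\eps2^{-\lambda}+\frac{c_0}{n},
\]
which is false for large $\lambda$.

So the procedure forges a signature on a new message with probability at least $g/6$. Its size is
polynomial in $N$ and the size of the sanitizer. Both parts of the lemma follow. \qed

\end{document}
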